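# Vertex-minor-closed classes are polynomially χ-bounded

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every graph $H$ there is a constant $d$ such that every graph $G$ with no vertex-minor isomorphic to $H$ satisfies $\chi(G)\le\omega(G)^d$. This is the polynomial form of Geelen's χ-boundedness conjecture, and it answers a question of Kim, Kwon, Oum and Sivaraman. The proof does not use the conjectured structure theorem for vertex-minors.

## 1. Introduction

*Local complementation* at a vertex $v$ of a graph $G$ replaces the subgraph induced on $N(v)$ by its complement. The result is denoted by $G*v$. A *vertex-minor* of $G$ is a graph obtained by local complementations and vertex deletions.

Geelen conjectured that, for every $H$, the graphs with no $H$ vertex-minor have chromatic number bounded by a function of their clique number. Dvořák and Král' [10] proved such a bound for graphs of bounded rank-width, and for $H=W_5$. Davies [8] proved the conjecture in full, and another proof appears in [15].

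Kim, Kwon, Oum and Sivaraman [16] asked whether the function can always be a polynomial; see also [2, 8]. They proved this when $H$ is a cycle, and showed that 1-joins preserve polynomial bounds. The strongest previous polynomial bounds are the following.

* Circle graphs are polynomially χ-bounded (Davies and McCarty [9]).
* Graphs of bounded rank-width are polynomially χ-bounded (Bonamy and Pilipczuk [2]). By the grid theorem of Geelen, Kwon, McCarty and Wollan [12], this answers the question when $H$ is a circle graph.

We answer the question for every $H$.

**Theorem 1.** *For every graph $H$ there is $d$ such that every graph $G$ with no vertex-minor isomorphic to $H$ satisfies $\chi(G)\le\omega(G)^d$.*

In particular, such a graph has a stable set of size at least $|V(G)|/\omega(G)^d$. This strengthens the Erdős–Hajnal property proved by Chudnovsky and Oum [6].

One step of the proof is of independent interest.

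**Theorem 2.** *For every graph $H$ there is $\kappa$ such that every graph $G$ with at least one edge and no vertex-minor isomorphic to $H$ satisfies*
$$\chi(G)\le \omega(G)^{\kappa}\max_{v}\chi(G[N(v)]).$$

**Outline.** Section 3 describes configurations, called arrays, that force every graph as a vertex-minor. Sections 4 and 5 use them to prove Theorem 2. Section 6 shows, for arbitrary graphs, that failure of a polynomial bound is inherited by a set whose edges are all distinguished from outside. Section 7 makes the distinguishing vertices recognisable by a bounded set of vertices. Section 8 iterates this step. The resulting sets are then either edge-unions of boundedly many comparability graphs, or they contain many failures of transitivity, from which we build an array.

## 2. Preliminaries

Graphs are finite and simple. A *proper class* is a class closed under isomorphism and vertex-minors that does not contain all graphs. Throughout, $\mathcal C$ is a proper class, and constants may depend on $\mathcal C$.

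Write $A(u,v)\in\mathbb F_2$ for adjacency, with $A(v,v)=0$. Write $\chi(X)$ and $\omega(X)$ for $\chi(G[X])$ and $\omega(G[X])$. Two disjoint sets are *complete* if all edges between them are present, *anticomplete* if none is, and *pure* in either case.

A vertex $z$ *distinguishes* $u$ and $v$ if $A(z,u)\ne A(z,v)$. It *splits* a set $M$ if $z\in M$ or $z$ distinguishes two vertices of $M$. The *$Z$-type* of a vertex records, for each $z\in Z$, whether it is equal to $z$, adjacent to $z$, or neither. There are at most $3^{|Z|}$ types. A set of two or more vertices of the same $Z$-type is split by no vertex of $Z$.

### Known results

For an edge $vw$, put $G\wedge vw=G*v*w*v$.

**(T1)** ([3]; see [12, Lemma 2.3].) If $F$ is a vertex-minor of $G$ and $v\in V(G)\setminus V(F)$, then $F$ is a vertex-minor of $G-v$, of $G*v-v$, or of $G\wedge vw-v$ for a neighbour $w$ of $v$.

**(T2)** (See [19].) Every fundamental graph of a minor of a binary matroid $M$ is a vertex-minor of every fundamental graph of $M$.

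**(T3)** (Korhonen and Lokshtanov [17].) For every $F$ there is $C$ with the following property. From any graph with $n$ vertices, $m\geq1$ edges and no $F$ induced minor, one can delete at most $C\sqrt m$ vertices so that every component has at most $2n/3$ vertices.

**(T4)** (Rödl [20].) For every $F$ and $\eta>0$ there is $\rho>0$ such that every $n$-vertex graph with no induced $F$ has a set of $\lceil\rho n\rceil$ vertices of edge density at most $\eta$ or at least $1-\eta$.

**(T5)** ([5].) If the neighbourhoods in a hereditary class have unbounded VC-dimension, then the class contains all bipartite graphs, all co-bipartite graphs, or all split graphs.

**(T6)** (The ε-net theorem [14].) Given a set system of VC-dimension at most $D$ and a probability measure on its finite ground set, some set of size bounded in terms of $D$ and $\xi$ meets every member of measure at least $\xi$. We also use that Boolean combinations of boundedly many members again form a system of bounded VC-dimension.

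**(T7)** (Kővári, Sós and Turán [18].) A $K_{m,m}$-free subgraph of $K_{n,n}$ has $O_m(n^{2-1/m})$ edges.

**(T8)** (The product Ramsey theorem; see [13].) Colour the ordered pairs of points of $[N]^k$ with a fixed number of colours. If $N$ is large enough, there are $I_1,\dots,I_k\subseteq[N]$ of any prescribed size such that, on $I_1\times\dots\times I_k$, the colour of $(x,y)$ depends only on which of $<,=,>$ holds in each coordinate.

To *homogenize* an indexed family is to apply (T8), with colours recording the adjacencies under discussion, and then to renumber the remaining indices.

### Flips and eliminations

A *flip* complements the subgraph induced on a set of vertices. Complementing the edges between two disjoint sets takes three flips. The next lemma is standard.

**Lemma 3.** *For every $q$, the graphs obtained from members of $\mathcal C$ by at most $q$ flips are contained in a proper class.*

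*Proof.* It suffices to treat $q=1$. Take $H\notin\mathcal C$, and let $H'$ be the disjoint union of $H$ and its complement. Let $J$ consist of three disjoint copies of the fourth lexicographic power of $H'$. After any two vertices are deleted from $J$, every 4-colouring of the rest has a monochromatic induced $H'$.

A flip of $G\in\mathcal C$ equals $G^+*v-v$, where $G^+$ is $G$ with one new vertex $v$. We show that $G^+$ has no $J$ vertex-minor. Suppose local complementations turn $G^+$ into a graph $G'$ with an induced $J$. By (T1), $G$ differs only by local complementations from one of $G'-v$, $G'*v-v$ and $G'\wedge vw-v$.

Choose an induced $H'$ in $G'$ that avoids $v$ and $w$ and whose vertices all have the same adjacency to them. In each of the three graphs, this copy is unchanged or complemented, so it contains $H$. Hence $H\in\mathcal C$, a contradiction. ∎

To *eliminate* a pair $\{p,p'\}$, form $G*p*p'$ if $p,p'$ are nonadjacent, and $G\wedge pp'$ if they are adjacent. Then delete $p$ and $p'$. In these two cases, $A(u,v)$ changes respectively by
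$$A(u,p)A(v,p)+A(u,p')A(v,p')\quad\text{and}\quad A(u,p)A(v,p')+A(u,p')A(v,p).\tag{1}$$
If $v$ does not distinguish $p$ and $p'$, both expressions equal
$$\bigl(A(u,p)+A(u,p')\bigr)A(v,p).\tag{2}$$

## 3. Arrays

This section extends Davies's use of "interfered" subdivisions and simulated contractions [8].

An *$n$-array* consists of distinct vertices $x_{ij}$, called *cells*, and $r_i,c_j$, called *selectors*, for $i,j\in[n]$. Cell $x_{ij}$ lies in row $i$ and column $j$. We require constants $\gamma,\rho,\sigma\in\mathbb F_2$ such that:

* **(A1)** $A(x_{ij},x_{i'j'})=\gamma$ whenever $i\ne i'$ and $j\ne j'$;
* **(A2)** $A(r_i,x_{ij})=\rho+1$, and $A(r_i,x_{i'j})=\rho$ for $i'>i$;
* **(A3)** $A(c_j,x_{ij})=\sigma+1$, and $A(c_j,x_{ij'})=\sigma$ for $j'>j$.

All other adjacencies are arbitrary. When exhibiting an array, we may reverse the order of its rows or columns.

**Lemma 4.** *For some $n$, no graph in $\mathcal C$ contains an $n$-array.*

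*Proof.* Suppose there are arbitrarily large arrays, and homogenize them. By Lemma 3 we may apply a fixed number of flips. So assume that $\gamma=\rho=\sigma=0$ and that the selectors form a stable set. The rows are all cliques or all stable. The neighbourhood of $r_i$ is either always row $i$, or always rows $1,\dots,i$. The same holds for columns.

Keep as cells only the $x_{ij}$ with $i,j<n$, together with their selectors. If the rows are cliques, replace each $r_i$ by $x_{in}$. If the columns are cliques, replace each $c_j$ by $x_{nj}$. At most two further flips make the selectors stable again. Now locally complement at every replacement selector. This makes the cells stable.

In the resulting bipartite graph, the neighbourhood of $x_{ij}$ has incidence vector $u_i+v_j$, where the vectors $u_1,\dots,u_{n-1},v_1,\dots,v_{n-1}$ are linearly independent. The graph is therefore a fundamental graph of a binary matroid having $M(K_{n-1,n-1})$ as a restriction.

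For large $n$, this matroid has an $M(K_{t+1})$ minor. The fundamental graph of that minor with respect to a star is the 1-subdivision of $K_t$, which is thus a vertex-minor by (T2). Each subdivision vertex can be deleted, with or without first locally complementing at it. This yields every graph on $t$ vertices. Since $t$ is arbitrary, we have a contradiction. ∎

We next allow connected sets as selectors. An *operation in $O$* is a local complementation at, or a deletion of, a vertex of $O$. Operations in $O$ do not affect outside vertices with no neighbour in $O$. The set of pairs outside $O$ that they toggle does not depend on the edges outside $O$.

**Lemma 5.** *For every $t$ there is $N$ with the following property. Let $O$ be a connected set, and let $T$ be a set of at least $N$ vertices outside $O$, each with a neighbour in $O$. Then operations in $O$ can reduce it to one vertex with at least $t$ neighbours in $T$.*

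*Proof.* Use operations in $O$ to make $|O|$ as small as possible, subject to $O$ being connected and dominating $T$. Local complementations in $O$ preserve both properties. If $|O|$ is bounded in terms of $t$, the pigeonhole principle finishes the proof. So assume that $|O|$ is large.

Then $G[O]$ has a vertex of large degree or a long induced path $p_0p_1\dots p_k$. In the second case, local complementations at $p_1,\dots,p_{k-1}$ in order make $p_k$ adjacent to all of $p_0,\dots,p_{k-1}$. So we may assume that some $v\in O$ has large degree in $G[O]$. By Ramsey's theorem, and a local complementation at $v$ if needed, $v$ has pairwise nonadjacent neighbours $y_1,\dots,y_t$ in $O$.

If $y_i$ is not a cut vertex of $G[O]$, let $Q_i$ be the one-vertex path $y_i$. Otherwise, take a component of $G[O]-y_i$ not containing $v$. Let $Q_i$ be a shortest path in $G[O]$ from $y_i$ to a vertex of that component farthest from $y_i$.

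The paths $Q_i$ and the vertex $v$ induce a subdivided star, and the last vertex of each $Q_i$ is not a cut vertex of $G[O]$. By minimality, that last vertex is the only neighbour in $O$ of some $u_i\in T$.

Delete the rest of $O$. Repeatedly locally complement at a leaf other than $v$ and delete it. At the end, $v$ is adjacent to $u_1,\dots,u_t$. ∎

**Lemma 6.** *For every $k$ there is $n$ with the following property. Let $x_{ij}$, for $i,j\in[n]$, be distinct vertices, called cells. Let $R_1,\dots,R_n$ be pairwise anticomplete connected sets containing no cell, all of whose outside neighbours are cells. Suppose that $x_{ij}$ has a neighbour in $R_i$, and $x_{i'j}$ has none in $R_i$ for $i'>i$.*

*Then we can retain $k$ rows and $k$ columns, and use operations in $\bigcup R_i$ to reduce $\bigcup R_i$ to vertices $r_i$ satisfying (A2) with $\rho=0$. Outside $\bigcup R_i$, only pairs of cells in a common row change adjacency.*

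*Proof.* After homogenizing, either each $R_i$ has neighbours only in row $i$, or each $R_i$ dominates rows $1,\dots,i$.

In the first case, apply Lemma 5 to $k$ sets $R_i$ in turn. Each time, take $T$ to be the surviving cells of row $i$, and retain only the columns in which the resulting vertex has a neighbour.

In the second case, start with $K$ columns, where $K$ is large enough for $k$ successive applications of Lemma 5. Choose $i_1<\dots<i_{k+1}$ with gaps greater than $2^{(kK)^2}$, and keep only the cells in rows $i_1,\dots,i_k$.

For $a=1,\dots,k$ in turn, consider the sets $R_i$ with $i_a\le i<i_{a+1}$. Each dominates row $i_a$ and is anticomplete to the later retained rows. Lemma 5, applied to the surviving cells of row $i_a$, gives a sequence of operations in each such set. Two of these sequences toggle exactly the same pairs of cells. Perform both, so that their effects on the cells cancel. Keep one of the two resulting vertices as the selector, and retain only the columns in which it has a neighbour in row $i_a$.

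In both cases, delete the unused vertices of $\bigcup R_i$. ∎

A *connected $n$-array* consists of distinct cells $x_{ij}$ satisfying (A1) with $\gamma=0$, and pairwise disjoint connected sets $R_i,C_j$ containing no cell, such that:

* $x_{ij}$ has neighbours in $R_i$ and in $C_j$, none in $R_{i'}$ for $i'<i$, and none in $C_{j'}$ for $j'<j$;
* every $R_i$ is anticomplete to every $C_j$;
* each of the families $(R_i)$ and $(C_j)$ either is pairwise anticomplete or consists of singletons.

**Corollary 7.** *The graphs in $\mathcal C$ have no connected $n$-array for some $n$. They also exclude some induced minor, and their neighbourhoods have bounded VC-dimension.*

*Proof.* Restrict to the vertices of a large connected array. Apply Lemma 6 to the rows and then to the columns, skipping a family of singletons. This gives a large array in a vertex-minor, contrary to Lemma 4.

Now consider an induced minor model of the 1-subdivision of $K_{n,n}$, with branch sets $R_i,C_j$ for the original vertices. In the branch set between $R_i$ and $C_j$, take a shortest path from a neighbour of $R_i$ to a neighbour of $C_j$. Call its last vertex $x_{ij}$, and add its other vertices to $R_i$. This gives a connected $n$-array, so $n$ is bounded.

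Finally, each class in (T5) yields all 1-subdivisions of complete graphs after at most two flips. So the last assertion follows from Lemma 3. ∎

## 4. Colouring graphs with few vertices

We combine separators with complete pairs, as Fox and Pach did for string graphs [11].

**Lemma 8.** *For every $\delta>0$ there is $c>0$ such that every $G\in\mathcal C$ with $n$ vertices and at least $\delta n^2$ edges contains two sets of size at least $cn$ that are complete to each other.*

*Proof.* We may assume that $n$ is large. Choose $\eta>0$ small in terms of $\mathcal C$, take $\rho$ from (T4), and put $\xi=\delta\eta\rho^2/2$.

By (T6), a set of bounded size meets every set $N(u)\triangle N(v)$ of size at least $\xi n$. Partition $V(G)$ by neighbourhoods in this set. We get at most $r$ classes, where $r$ is a constant. Within a class, any two neighbourhoods differ in at most $\xi n$ vertices.

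Choose $u,v$ independently and uniformly from $V(G)$. Choose $u',v'$ independently and uniformly from their respective classes. Changing one vertex at a time gives
$$\Pr[A(u,v)\ne A(u',v')]\le2\xi.$$
With probability at least $2\delta-2\xi\ge\delta$, the vertices $u,v$ are adjacent and both their classes have size at least $\xi n/r$. So there are two such classes, possibly equal, between which at most a fraction $2\xi/\delta=\eta\rho^2$ of the ordered pairs are nonadjacent.

By averaging, these classes have disjoint subsets of size $\lfloor\xi n/(2r)\rfloor$ with the same bound. Apply (T4) to both. We obtain sets $U,U'$ of equal size $m=\Omega(n)$, each of density at most $\eta$ or at least $1-\eta$, with at most $\eta m^2$ nonedges between them.

In $G[U\cup U']$, complement the edges between $U$ and $U'$, and flip each of $U,U'$ that is dense. The resulting graph $F$ has at most $2\eta m^2$ edges. By Lemma 3 and Corollary 7, (T3) applies to its induced subgraphs with a constant $C$ independent of $\eta$.

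Apply (T3) to every component with more than $m/10$ vertices, for eight rounds. This deletes at most $160C\sqrt{2\eta}\,m\le m/10$ vertices and leaves components of size at most $m/10$.

Take a minimal union of these components containing at least $m/4$ vertices of one of $U,U'$, say $U$. It contains at most $m/4+m/10$ vertices of $U'$. Thus at least $m/2$ vertices of $U'$ lie in the other components. These subsets of $U$ and $U'$ are anticomplete in $F$, and hence complete in $G$. ∎

**Lemma 9.** *For every $\varepsilon>0$ there is $d$ such that every $n$-vertex graph $G\in\mathcal C$ satisfies $\chi(G)\le n^\varepsilon\omega(G)^d$.*

*Proof.* Take $C$ from (T3). Choose $\delta>0$ with $(C\sqrt\delta)^\varepsilon+(2/3)^\varepsilon\le1$. Take $c$ from Lemma 8, and choose $d$ with $(1-c)^\varepsilon+2^{-d}\le1$.

We use induction on $n$, and may assume that $\omega=\omega(G)\ge2$. If $G$ has fewer than $\delta n^2$ edges, colour the separator from (T3) with one palette and the remaining components with another. This gives
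$$\chi(G)\le\bigl((C\sqrt\delta\,n)^\varepsilon+(2n/3)^\varepsilon\bigr)\omega^d\le n^\varepsilon\omega^d.$$
Otherwise, one of the two sets from Lemma 8 has clique number at most $\omega/2$. Colouring it separately from the rest gives
$$\chi(G)\le n^\varepsilon(\omega/2)^d+((1-c)n)^\varepsilon\omega^d\le n^\varepsilon\omega^d.\qquad∎$$

## 5. Proof of Theorem 2

Let $G\in\mathcal C$ have an edge. Put $\omega=\omega(G)$ and $\tau=\max_v\chi(N(v))$. We use a decomposition by shortest paths, in the spirit of Andreae's argument for excluded minors [1].

### The decomposition

We partition $V(G)$ into pieces $P_1,P_2,\dots$. At step $j$, choose a component $S_j$ of $G-(P_1\cup\dots\cup P_{j-1})$. Let $I_j$ be the set of $i<j$ such that $P_i$ has a neighbour in $S_j$. For each $i\in I_j$, choose $x_{ji}\in P_i$ with a neighbour in $S_j$.

Fix a root in $S_j$. Let $O_j$ consist of the root and, for each $i\in I_j$, the vertices of a shortest path in $G[S_j]$ from the root to a neighbour of $x_{ji}$. Put
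$$K_j=O_j\cup\{x_{ji}:i\in I_j\},\qquad P_j=S_j\cap N[K_j].$$

We shall prove that $|I_j|\le D$ for all $j$, where $D\ge1$ is a fixed power of $\omega$. First we explain why this suffices.

Let $Q$ be a shortest path in $G[S_j]$. Assign each vertex of $S_j\cap N[Q]$ to an equal or adjacent vertex of $Q$. Vertices assigned to positions at least four apart are nonadjacent. Hence $\chi(S_j\cap N[Q])\le4(\tau+1)\le8\tau$, and so $\chi(P_j)\le9D\tau$. Each piece is adjacent to at most $D$ earlier pieces. Therefore $\chi(G)\le9D(D+1)\tau$, which proves the theorem.

### Bounding $|I_j|$

If $i\in I_j$, then $S_j\subseteq S_i$. So for $i<i'$ in $I_j$ we have $i\in I_{i'}$ and $S_{i'}\subseteq S_i\setminus P_i$. In particular,
$$K_i\text{ is anticomplete to }S_{i'},\text{ which contains }O_{i'}\text{ and }P_{i'}.\tag{3}$$

Suppose that $|I_j|\ge2n$. Call its first $n$ elements *columns* and its last $n$ elements *rows*. For a row $l$ and a column $i$, call $x_{li}$ a cell. It has a neighbour in $O_l$. By (3), it has none in $O_{l'}$ for rows $l'>l$, and none in $O_{i'}$ for columns $i'<i$. The cells are therefore distinct, and they lie in none of these sets $O_l,O_i$.

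The cell $x_{li}$ has a neighbour in $K_i$. Call it *direct* if it has one in $O_i$. Otherwise choose a neighbour $y_{li}\in K_i\setminus O_i$, and note that $y_{li}$ has a neighbour in $O_i$.

**Claim.** *There is a constant $m$ for which no $m$ rows and $m$ columns have the following property: their cells form a stable set, and either all these cells are direct, or none is direct and their vertices $y_{li}$ form a stable set.*

*Proof.* Suppose that $m$ is large, and homogenize. We find a large connected array in a vertex-minor, contradicting Corollary 7. In the first two cases, the row selectors are the sets $O_l$.

*Case 1: some cell has a neighbour in $O_{i'}$ for a column $i'$.* If the cells are direct, use $O_i$ as the selector of column $i$. Otherwise, $x_{li}$ has a neighbour in $O_{i'}$ whenever $i'>i$. Keep alternate columns and use $O_{i+1}$ as the selector of column $i$.

We may now assume that the cells are anticomplete to all column sets $O_i$. So every $y_{li}$ is defined. By (3), $y_{li}$ is anticomplete to all row sets $O_{l'}$, to the columns $i'>i$, and to the sets $O_{i'}$ with $i'>i$. It is not a cell, and it lies in none of the sets $O_{l'},O_{i'}$.

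*Case 2: some $y_{li}$ is adjacent to a cell outside row $l$.* By homogeneity, we can discard the first or last row, say $l^*$, so that one of the following holds for all relevant $i$: either $y_{l^*i}$ is complete to column $i$, or $y_{l^*,i+1}$ is. Keep alternate columns, and use these vertices as singleton column selectors.

*Case 3: each $y_{li}$ is adjacent to no cell outside row $l$.* In each row $l$, the matrix $\bigl(A(y_{li},x_{li'})\bigr)_{i,i'}$ is triangular with ones on the diagonal. In particular, the $y_{li}$ are distinct. We make them the cells of a connected array with column selectors $O_i$.

Restrict to the vertices under discussion. Apply Lemma 6 to the row sets $O_l$ and the vertices $x_{li}$, obtaining selectors $r_l$. Homogenize again. Vertices $x_{li}$ in different rows are still nonadjacent, and the rows of $x$'s are all cliques or all stable.

If they are cliques, use them as the connected row selectors for the $y_{li}$.

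If they are stable, use invertibility of the triangular matrix to choose a subset of each row $l$ in which every $y_{li}$ has an odd number of neighbours. Locally complement at all chosen vertices. Then $y_{li}$ is adjacent to $r_l$, and not to $r_{l'}$ for $l'>l$. Vertices $y_{li}$ in different rows remain nonadjacent, and the sets $O_i$ are unaffected. So the $r_l$ serve as singleton row selectors. ∎

By Lemma 9 with $\varepsilon=1/(8m)$, the subgraph induced on all the $x_{li}$ and $y_{li}$ has a proper colouring with $q\le(2n^2)^\varepsilon\omega^d$ colours. Label $(l,i)$ by the colour of $x_{li}$, together with the colour of $y_{li}$ or the word "direct".

Some label occurs at least $n^2/(2q^2)$ times. By the Claim, its occurrences contain no $m\times m$ subgrid. Now (T7) gives
$$n^{1/m}=O(q^2)=O\bigl(n^{1/(2m)}\omega^{2d}\bigr).$$
Thus $n=O(\omega^{4md})$. This bounds $|I_j|$ as required and proves Theorem 2. ∎

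### The exponent of a set

For $X\subseteq V(G)$, let $e(X)$ be the least real $d\ge1$ such that $\chi(U)\le\omega(U)^d$ for all $U\subseteq X$. Put $e(G)=e(V(G))$. Theorem 1 says that $e$ is bounded on $\mathcal C$. Using separate palettes gives
$$e(X_1\cup\dots\cup X_r)\le\max_i e(X_i)+\log_2r.\tag{4}$$

**Corollary 10.** *There is $\kappa'$ such that, for every $G\in\mathcal C$, every nonempty $X\subseteq V(G)$ has a vertex $v$ with*
$$\min\{e(X\cap N(v)),\,e(X\setminus N[v])\}\ge e(X)-\kappa'.$$

*Proof.* Let $d$ be the maximum over $v\in X$ of the left side. Let $X_1=\{v\in X:e(X\cap N(v))\le d\}$ and $X_2=X\setminus X_1$. Theorem 2 gives $e(X_1)\le d+\kappa$.

For $U\subseteq X_2$, take a maximal clique $K$ in $U$. The sets $U\setminus N(v)$, for $v\in K$, cover $U$, and each has chromatic number at most $\omega(U)^d$. Hence $e(X_2)\le d+1$. Now apply (4). ∎

## 6. Covers

A *cover* is a triple $(X,W,Z)$ of disjoint vertex sets, with $X\neq\emptyset$, such that:

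1. the ends of every edge of $G[X]$ are distinguished by a vertex of $W$;
2. no vertex of $Z$ splits $X$;
3. every vertex of $W$ is distinguished from the vertices of $X$ by some vertex of $Z$.

The next lemma holds for all graphs. It uses the delayed decomposition of Bourneuf and Thomassé [4]. The counting by clique number is in the spirit of [7].

**Lemma 11.** *Every nonempty graph $G$ has a cover $(X,W,Z)$ with $e(X)\ge e(G)/12$.*

*Proof.* Let $d\ge1$ be the maximum of $e(X)$ over all covers, and put $\omega=\omega(G)$. We show that $\chi(G)\le\omega^{6d+6}$. Covers in induced subgraphs are covers in $G$, so the same argument then gives $e(G)\le 6d+6\le12d$. We may assume that $\omega\ge2$.

**The decomposition.** At level $0$, the only part is $V(G)$. The parts at level $h+1$ are the *children* of the parts $X$ at level $h$, defined as follows.

* A singleton is its own only child.
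* If a vertex outside $X$ splits $X$, partition $X$ by neighbourhoods outside $X$.
* Otherwise, if $|X|\geq2$, partition $X$ into one vertex and the rest.

Let $X_h(v)$ be the level-$h$ part containing $v$. Eventually it equals $\{v\}$. No vertex outside a part splits any of its children. Therefore
$$X_h(u)\ne X_h(v)\ \Longrightarrow\ X_{h+1}(u)\text{ and }X_{h+1}(v)\text{ are pure}.\tag{5}$$

We also have:
$$\text{if }U\subseteq X\text{ meets each child of the part }X\text{ in a stable set, then }\chi(U)\le\omega(U)^d.\tag{6}$$
If $X$ has at most two children, then $G[U]$ is bipartite and (6) holds. Otherwise $X$ has a parent $X^+$, and both $X$ and $X^+$ were partitioned by the second rule. For nonempty $U$, the triple $(U,X^+\setminus X,V(G)\setminus X^+)$ is then a cover, which gives (6).

**Profiles.** Put $s(X)=\lfloor\log_2\omega(X)\rfloor$. The *profile* of $v$ is the set $\{s(X_h(v)):h\ge0\}$. There are at most $\omega$ profiles, and we use a separate palette for each.

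Fix a profile $s_0>s_1>\dots>s_r=0$, put $s_{r+1}=0$, and let $V'$ be the set of vertices with this profile. The *$i$-part* of $v\in V'$ is the first part $X_h(v)$ with $s(X_h(v))=s_i$. The $i$-parts induce a partition of $V'$, which is refined by the $(i+1)$-parts.

Let $\chi_i$ be the maximum of $\chi(B\cap V')$ over the $i$-parts $B$. Then $\chi_r=1$ and $\chi_0=\chi(V')$. We claim that
$$\chi_i\le3t_i^{2d+1}\chi_{i+1},\qquad\text{where }t_i=2^{s_i-s_{i+2}+1}.\tag{7}$$

Fix an $i$-part $B$. Colour the vertices of $V'$ in each $(i+1)$-part inside $B$, using the same $\chi_{i+1}$ colours for every such part. Let $U$ be a colour class. It suffices to prove $\chi(U)\le3t_i^{2d+1}$. For $u\in U$, let $h(u)$ be the level of its $(i+1)$-part.

Consider an edge $uv$ in $U$, and let $m$ be the last level at which $u,v$ share a part. They lie in different $(i+1)$-parts, so $m<\min\{h(u),h(v)\}$. By (5), $X_{m+2}(u)$ and $X_{m+2}(v)$ are complete to each other. They cannot both have clique number at least $2^{s_i}$, because $\omega(B)<2^{s_i+1}$. Thus
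$$m+1\le\min\{h(u),h(v)\}\le m+2.\tag{8}$$

For a clique in $U$, the corresponding sets $X_{h(u)+1}(u)$ are pairwise complete. Each has clique number at least $2^{s_{i+2}}$. Hence $\omega(U)\le t_i$.

Partition $U$ by $h(u)$ modulo $3$. Within each class, treat two kinds of edges separately.

*Edges with $h(u)=h(v)=h$.* The set $\{u\in U:h(u)=h\}$ is stable within each level-$h$ part. Apply (6) within each level-$(h-1)$ part. If $h\geq2$, apply it again to each resulting colour class within each level-$(h-2)$ part. By (8), this properly colours all these edges with at most $t_i^{2d}$ colours. The same colours serve for every $h$.

*Edges with $h(u)\ne h(v)$.* Orient them towards larger $h$. We show that this orientation is transitive. Suppose $u\to v\to w$. By (8), $v$ and $w$ share a part at level $h(v)-2\ge h(u)+1$. The vertex $u$ is complete to $X_{h(u)+1}(v)$, so $u\to w$. Colouring each vertex by the length of a longest directed path ending there therefore uses at most $t_i$ colours.

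The product of these colourings proves (7). Finally, $r\le s_0\le\log_2\omega$ and $\prod_{i<r}t_i\le2^{r+2s_0}\le\omega^3$. Hence
$$\chi(G)\le\omega\cdot\omega^2\cdot\omega^{3(2d+1)}=\omega^{6d+6}.\qquad∎$$

## 7. Covers with bounded $Z$

An *$L$-gadget* is a set of at most $L$ vertices with at most $L$ specified subsets, called *clusters*. A vertex *splits* a gadget if it splits one of its clusters.

**Lemma 12.** *For all $L,N$ there is $s$ with the following property. Let $G\in\mathcal C$, let $Z_0$ be a set of at most $L$ vertices, and let $\mathcal G_1,\dots,\mathcal G_N$ be families of $L$-gadgets. Suppose that for every $l$ and every set $Z$ of at most $s$ vertices, some member of $\mathcal G_l$ is split by no vertex of $Z$.*

*Then we can choose $g_l\in\mathcal G_l$ so that each $g_l$ is split by no vertex of $Z_0$ and by no vertex of any $g_{l'}$ with $l'\ne l$.*

*Proof.* The vertices splitting a gadget form a Boolean combination of boundedly many neighbourhoods and singletons. By Corollary 7, these sets form a system of bounded VC-dimension. Take $s$ from (T6) with $\xi=1/(2LN^2)$.

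By hypothesis, no probability measure on $V(G)$ gives measure at least $\xi$ to the splitting set of every member of $\mathcal G_l$. By the minimax theorem, there is a distribution on $\mathcal G_l$ under which each fixed vertex splits the gadget with probability less than $\xi$.

Sample the $g_l$ independently from these distributions. The conclusion fails with probability at most $LN^2\xi<1$. ∎

**Lemma 13.** *There is $s=s(\mathcal C)$ such that, for every $d$, every $G\in\mathcal C$ with $e(G)$ sufficiently large has a cover $(X,W,Z)$ with $|Z|\le s$ and $e(X)\ge d$.*

*Proof.* Fix $N$ large in terms of $\mathcal C$. Take $s$ from Lemma 12 with $L=2N+2$.

Put $X_0=V(G)$. For $i=1,\dots,N$, apply Corollary 10 twice to find $\alpha_i,\beta_i\in X_{i-1}$ and a set $X_i'\subseteq X_{i-1}$ such that $X_i'$ is anticomplete to $\alpha_i$, complete to $\beta_i$, and $e(X_i')\ge e(X_{i-1})-2\kappa'$. Then apply Lemma 11 to obtain a cover $(X_i,W_i,Z_i)$ in $G[X_i']$. By taking $e(G)$ large, we can make $e(X_N)$ as large as we wish.

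For each edge $uv$ of $G[X_N]$ and each $i$, choose $w_i\in W_i$ distinguishing $u$ and $v$. Choose $y_i\in Z_i$ distinguishing $w_i$ from $X_i$. These $2N+2$ vertices form a gadget with the single cluster $\{u,v,w_1,\dots,w_N\}$.

**Suppose some set $Z$ of at most $s$ vertices contains a splitting vertex for every gadget.** By (4), some $Z$-type class $X$ of $X_N$ has $e(X)\ge\max\{d,2\}$. In particular, $X$ is disjoint from $Z$. Let $W$ consist of the vertices outside $Z$ that are distinguished from $X$ by a vertex of $Z$.

Consider the gadget of an edge $uv$ in $X$. None of its vertices $w_i$ belongs to $Z$, since they distinguish $u$ and $v$. Its cluster is split by a vertex of $Z$, so some $w_i$ belongs to $W$. Thus $(X,W,Z)$ is the required cover.

**Suppose there is no such $Z$.** Apply Lemma 12 with $Z_0=\{\alpha_i,\beta_i:i\in[N]\}$. We obtain $N$ gadgets, with vertices $u_l,v_l,w_{li},y_{li}$ and clusters $M_l$. Homogenize over $(l,i)$.

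By Lemma 3 we may complement the whole graph. So assume that every $y_{li}$ is anticomplete to $X_i$. Let $c_i$ be whichever of $\alpha_i,\beta_i$ is now complete to $X_i'$. We have the following properties.

* The vertex $y_{li}$ is adjacent to $w_{li}$. For $l'\ne l$ it is anticomplete to $M_{l'}$, since it is nonadjacent to $u_{l'}$ and does not split $M_{l'}$. In particular, the $y_{li}$ are distinct.
* For $j>i$, the vertex $y_{li}$ is nonadjacent to $c_j$ and to every $y_{l'j}$, since these lie in $X_i$. It is adjacent to $c_i$.
* Each $c_i$ is complete to each $M_l$.
* The clusters are pairwise complete or pairwise anticomplete.

If the clusters are pairwise complete, flip their union. Also complement the edges between their union and the set of all $c_i$.

By homogeneity, one of $u_l,v_l$ is adjacent to all retained vertices $w_{li}$. Together with them it forms a connected set $R_l$. The cells $y_{li}$, the row selectors $R_l$ and the column selectors $\{c_i\}$ form a connected array. For large $N$, this contradicts Corollary 7 and Lemma 3. ∎

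## 8. Proof of Theorem 1

Suppose that $e$ is unbounded on $\mathcal C$. Let $n$ be as in Lemma 4, let $s$ be as in Lemma 13, and fix $N$ sufficiently large in terms of $n$ and $s$. We shall find an $n$-array in a member of $\mathcal C$.

Take $G\in\mathcal C$ with $e(G)$ very large, and put $X_0=V(G)$. Repeated use of Lemma 13 gives covers
$$(X_i,W_i,Z_i)\text{ in }G[X_{i-1}],\qquad |Z_i|\le s\qquad(i\in[N]),$$
with $e(X_N)$ as large as we wish.

Repeated use of Corollary 10 then gives vertices $t_1,\dots,t_N\in X_N$ and sets $Y_1,\dots,Y_N\subseteq X_N$ such that
$$t_k\text{ is complete to }Y_k\text{ and anticomplete to }Y_{k'}\text{ for }k'>k,\tag{9}$$
with every $e(Y_k)$ as large as we wish.

### Step 1. Failures of transitivity

Let $\mathcal G_k$ be the family of gadgets of the following form. Each consists of an induced path $abc$ in $Y_k$ and, for every $i\in[N]$, vertices $w_i,w_i'\in W_i$ with
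$$A(w_i,a)=A(w_i',b)\ne A(w_i,b)=A(w_i',c).\tag{10}$$
Its clusters are $\{a,b,c\}$ and the pairs $\{w_i,w_i'\}$.

Suppose a set $Z$ contains a splitting vertex for every member of $\mathcal G_k$. We show that $e(Y_k)$ is bounded in terms of $N$ and $|Z|$.

Order each $W_i$ linearly. For an ordered edge $(u,v)$ in $Y_k$, let $w_i(u,v)$ be the first vertex of $W_i$ distinguishing $u$ and $v$. The *signature* of $(u,v)$ records, for every $i$, the $Z$-type of $w_i(u,v)$ and its adjacency to $u$.

Suppose that $a,b,c\in Y_k$ have the same $Z$-type, and that $(a,b)$ and $(b,c)$ are ordered edges with the same signature. Then $w_i=w_i(a,b)$ and $w_i'=w_i(b,c)$ satisfy (10), so they are distinct. The earlier of them is the first vertex of $W_i$ distinguishing $a$ and $c$, and its adjacency to $a$ equals $A(w_i,a)$. In particular, $a\neq c$.

If $a$ and $c$ were nonadjacent, we would have a gadget split by no vertex of $Z$. So $(a,c)$ is an ordered edge, again with the same signature.

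Within a $Z$-type class, the ordered edges of each signature therefore form a strict partial order whose chains are cliques. Colouring by heights in all these orders gives
$$\chi(U)\le3^{|Z|}\,\omega(U)^{(2\cdot3^{|Z|})^N}\qquad(U\subseteq Y_k).$$
This is the claimed bound on $e(Y_k)$.

Since the $e(Y_k)$ are as large as we wish, Lemma 12 applies to $N$ copies of each $\mathcal G_k$. We obtain gadgets $g_{kl}\in\mathcal G_k$, for $k,l\in[N]$. None is split by a vertex of another, by a vertex of any $Z_i$, or by any $t_{k'}$. Every vertex of a gadget lies in a cluster, so the gadgets are disjoint from each other and from these vertices.

### Step 2. Homogenizing

For each gadget and each $i$, choose a vertex of $Z_i$ distinguishing $w_i$ from $X_i$. Associate with $(k,l,i)$ this vertex, the vertex $t_k$, and the vertices $a,b,c,w_i,w_i'$ of $g_{kl}$. Homogenize over $(k,l,i)$, recording all adjacencies and the position of the chosen vertex in a fixed enumeration of $Z_i$. The number of colours depends only on $s$. Keep $3n^2+3$ values of each index.

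The chosen vertex $z_i\in Z_i$ is now the same for all gadgets. There is a constant $\sigma$ such that, in every gadget,
$$A(z_i,w_i)=\sigma+1,\qquad A(z_i,a)=A(z_i,w_j)=\sigma\quad(j>i).\tag{11}$$
If necessary, exchange $a$ with $c$ and each $w_i$ with $w_i'$ in every gadget. By (10), we may then assume that
$$A(w_i,a)=A(w_i',b)=0,\qquad A(w_i,b)=A(w_i',c)=1.\tag{12}$$

Fix $k$, and use superscripts for $l$. For $i<j$, the value $A(w_i^l,w_j^{l'})$ is a constant $\theta$ when $l<l'$, and a constant $\theta'$ when $l>l'$.

Suppose that $\theta=\theta'$. Take the $w_i^l$ as cells, with rows $l$ and columns $i$. They satisfy (A1), and the $z_i$ are column selectors by (11). The vertices $a^l,b^l$ have the same constant adjacency to later rows, and opposite adjacency to row $l$. So either the $a^l$ or the $b^l$ are row selectors. This gives an $n$-array, a contradiction.

Hence $\theta'=\theta+1$.

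### Step 3. Making one cell from three gadgets

Fix $k$, two indices $i<j$, and three consecutive values of $l$. From these three gadgets take three sets:

* the union of their clusters $\{a,b,c\}$;
* the union of their clusters $\{w_i,w_i'\}$;
* the union of their clusters $\{w_j,w_j'\}$.

Call the union $B$ of these sets a *block*, and call the three sets its *sorts*.

**Claim.** *Suppose $G[B]$ is an induced subgraph of a graph in which no vertex outside $B$ splits a sort. Let $\mathbf x,\mathbf p,\mathbf q$ be the incidence vectors, over $\mathbb F_2$, of the neighbourhoods outside $B$ of the three sorts. Then operations in $B$ can reduce it to one vertex with neighbourhood vector $\mathbf x+\mathbf p+\mathbf q$, without changing any adjacency outside $B$.*

*Proof.* The *vector* of a vertex of $B$ means its neighbourhood vector outside $B$. We only eliminate pairs whose two vertices have the same vector. By (2), this changes nothing outside $B$. It adds that vector to the vector of each remaining vertex that distinguishes the pair.

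We will use the following finishing move. Suppose two such pairs are pure to each other, and a further vertex distinguishes both pairs. By (2), after the first pair is eliminated, that vertex still distinguishes the second pair, whose vector is unchanged. Eliminating both pairs therefore adds both vectors to that vertex. We then delete the rest of $B$.

Use superscripts $-$ and $+$ for the first and last gadget, and no superscript for the middle one. Let $p^-,p,p^+$ be their vertices $w_i$. Put $q^\pm=w_j^\pm$, and let $q$ be either $w_j$ or $w_j'$ from the middle gadget. Since $\theta'=\theta+1$:

* if $A(p,q)=\theta$, then $\{p^-,p\}$ and $\{q,q^+\}$ are pure;
* if $A(p,q)=\theta+1$, then $\{p,p^+\}$ and $\{q^-,q\}$ are pure.

We are done if one of $a,b,c$ distinguishes both pairs in the applicable case.

Let $\epsilon_-$ be the adjacency of a vertex in a cluster $\{a,b,c\}$ to the vertices $w_i,w_i',w_j,w_j'$ of an earlier gadget. Let $\epsilon_+$ be the corresponding value for a later gadget. Both are well defined, by homogeneity and because gadgets do not split one another.

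If $\epsilon_-=\epsilon_+$, take $q=w_j$. By (12), one of $a,b$ has adjacency $\epsilon_-+1$ to both $p$ and $q$. It distinguishes all four pairs above, and we are done.

Otherwise we may assume that $\epsilon_-=0$ and $\epsilon_+=1$, by reversing the three gadgets and exchanging $\theta$ with $\theta'$ if necessary. Take $q=w_j'$.

The vertex $b$ distinguishes $\{p^-,p\}$ and $\{q,q^+\}$. So we may assume that $A(p,q)=\theta+1$. If $A(a,q)=1$, then $a$ distinguishes both $\{p,p^+\}$ and $\{q^-,q\}$. If $A(c,p)=0$, then $c$ does. The only remaining case has the following adjacencies.

| | $p^-$ | $p$ | $q$ | $q^+$ |
|---|---|---|---|---|
| $a^-$ | 0 | 1 | 1 | 1 |
| $b^-$ | 1 | 1 | 1 | 1 |
| $a$ | 0 | 0 | 0 | 1 |
| $b$ | 0 | 1 | 0 | 1 |
| $c$ | 0 | 1 | 1 | 1 |

We also have
$$A(p^-,q)=A(p^-,q^+)=A(p,q^+)=\theta,\qquad A(p,q)=\theta+1.$$
The set $\{a^-,b^-\}$ is pure to $\{a,b,c\}$, and $abc$ is an induced path. Delete the other vertices of $B$.

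Eliminate $\{a,b\}$, which is distinguished only by $c$ and $p$. Then eliminate $\{a^-,b^-\}$, which is distinguished only by $p^-$. By (1) and (2), afterwards:

* $c$ has vector $0$;
* $p^-$ and $p$ have vector $\mathbf p+\mathbf x$, while $q$ and $q^+$ have vector $\mathbf q$;
* all four adjacencies between $\{p^-,p\}$ and $\{q,q^+\}$ equal $\theta+1$;
* $c$ is adjacent to $p$ and $q$, and nonadjacent to $p^-$ and $q^+$.

The finishing move gives $c$ the vector $\mathbf x+\mathbf p+\mathbf q$. ∎

### Step 4. The array

For $(k,m)\in[n]^2$, choose a block $B_{km}$ using the index $k$, the indices $i=2m-1$ and $j=2m$, and three consecutive values of $l$. Choose these intervals of $l$ disjoint and increasing in the lexicographic order of $(k,m)$. Delete everything except the blocks and the vertices $t_k$ and $z_{2m-1}$, for $k,m\in[n]$.

By Step 1 and homogeneity, no vertex outside a block splits any of its sorts. This remains true after applying the Claim to another block, since the new vertex has a sum of old neighbourhood vectors. So we can apply the Claim to all blocks in turn. Let $x_{km}$ be the vertex obtained from $B_{km}$.

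The adjacency of $x_{km}$ to a retained vertex $t_{k'}$ or $z_i$ is the sum of the three original adjacencies of its sorts to that vertex. The adjacency of $x_{km}$ to $x_{k'm'}$ is the sum of the nine original adjacencies between their sorts. We verify the array conditions.

**(A1).** Let $k<k'$ and $m\ne m'$. The indices $2m-1,2m$ both precede, or both follow, the indices $2m'-1,2m'$. By homogeneity, the four terms between the $w$-sorts are equal, so they cancel. The two terms between the first sort of one block and the $w$-sorts of the other also cancel. Only the adjacency between the first sorts remains. It is constant, by homogeneity and the ordering of the intervals.

**(A2).** The vertex $t_k$ has the same adjacency to both $w$-sorts of a block, so those terms cancel. By (9), $A(t_k,x_{km})=1$, and $A(t_k,x_{k'm})=0$ for $k'>k$.

**(A3).** By (11),
$$A(z_{2m-1},x_{km})=\sigma+(\sigma+1)+\sigma=\sigma+1,$$
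while $A(z_{2m-1},x_{km'})=\sigma+\sigma+\sigma=\sigma$ for $m'>m$.

Thus a vertex-minor of $G$ contains an $n$-array, contradicting Lemma 4. Therefore $e$ is bounded on $\mathcal C$, which proves Theorem 1. ∎
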